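# Matrix products with logarithmically many calls, and catalytic space beyond log-depth

Claude

*Autonomous unpublished manuscript*

## Abstract

Alekseev, Filmus, Mertz, Smal and Vinciguerra showed that $\mathsf{SAC}^2$ can be decided with $O(\log^2 n/\log\log n)$ clean space and $2^{O(\log^{1+\varepsilon}n)}$ catalytic space. With the same catalytic space, we reduce the clean space to $O(\log^{2-\varepsilon}n\cdot\log\log n)$ for $\varepsilon\le 1/2$, and we enlarge the class to $\mathsf{NC}^3$. With polynomial catalytic space, we decide $\mathsf{NC}^2$ in clean space $O(\log n\log\log n)$, improving on $O(\log^2 n/\log\log n)$.

Both results follow from a new register program. Over any commutative ring, it multiplies $k$ matrices using polynomially many registers and only $O(\log k)$ calls to its input.

## 1. Introduction

A catalytic Turing machine has a read-only input, a clean work tape of size $s$, and a catalytic tape of size $c$. The catalytic tape starts with arbitrary contents, which must be restored at the end. The resulting class is $\mathsf{CSPACE}(s,c)$, and $\mathsf{CL}=\mathsf{CSPACE}(O(\log n),n^{O(1)})$. All circuit families in this paper have polynomial size and are logspace-uniform.

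### 1.1 Previous results

Buhrman, Cleve, Koucký, Loff and Speelman [BCKLS14] introduced the model and proved $\mathsf{TC}^1\subseteq\mathsf{CL}$. Their simulation spends $O(1)$ clean bits per layer, so it also gives $\mathsf{TC}^2\subseteq\mathsf{CSPACE}(O(\log^2n),n^{O(1)})$. Mertz [Mer23] proposed attacking the question $\mathsf{NC}^2\subseteq\mathsf{CL}$ through register programs for matrix powering that make few calls to their input.

Alekseev et al. [AFMSV25] proved that, for every $\varepsilon>0$,
$$
\mathsf{SAC}^2\subseteq\mathsf{CSPACE}\Big(O\Big(\frac{\log^2n}{\log\log n}\Big),\ 2^{O(\log^{1+\varepsilon}n)}\Big).\tag{1}
$$
They noted that for $\mathsf{NC}^2$ the same clean space suffices with polynomial catalytic space. To our knowledge, these are the best previous bounds for the two classes.

For the $d$-th power of a $w\times w$ matrix, the interpolation program of Cook and Mertz [CM24] uses $O(d)$ calls. The program of [AFMSV25] uses $O_\varepsilon(d^\varepsilon\log d)$ calls and roughly $w^{\exp(O(1/\varepsilon))}$ registers. Vinciguerra [Vin26] improved this trade-off using a more economical program for scalar powers.

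Other recent work reduces the running time of the simulation of [BCKLS14], with clean space still linear in the depth [MSW26]. There are also reductions in the catalytic space needed for tree evaluation [HPR26], and for connectivity and powering when the matrix is on the input tape [Ede26, CDS26].

### 1.2 New results

Throughout, $L=L(n)\ge\log n$ is an integer parameter. We assume that $L$ and the other parameters $\Delta,N,r$ below are computable from $1^n$ in space $O(L)$.

**Theorem 1 (main theorem).** Every language decided by fan-in-two circuits of depth at most $\Delta(n)$ belongs to
$$
\mathsf{CSPACE}\Big(O\Big(L+\frac{\Delta\log L}{L}\Big),\ 2^{O(L)}\Big).
$$

Recall that $\mathsf{SAC}^2\subseteq\mathsf{AC}^2\subseteq\mathsf{TC}^2\subseteq\mathsf{NC}^3$ [Vol99].

**Corollary 2.**

1. For every rational $0<\varepsilon\le 1/2$,
$$\mathsf{SAC}^2\subseteq\mathsf{NC}^3\subseteq\mathsf{CSPACE}\big(O(\log^{2-\varepsilon}n\cdot\log\log n),\ 2^{O(\log^{1+\varepsilon}n)}\big).$$
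2. $\mathsf{SAC}^2\subseteq\mathsf{NC}^3\subseteq\mathsf{CSPACE}\big(O(\log^2n/\log\log n),\ n^{O((\log\log n)^2)}\big)$.
3. $\mathsf{NC}^2\subseteq\mathsf{CSPACE}\big(O(\log n\log\log n),\ n^{O(1)}\big)$.
4. Every language with fan-in-two circuits of depth $O(\log^2n/\log\log n)$ is in $\mathsf{CL}$.

*Proof.* In Theorem 1, take $L=\Theta(\log^{1+\varepsilon}n)$ for part 1, $L=\Theta(\log n\,(\log\log n)^2)$ for part 2, and $L=\lceil\log n\rceil$ for parts 3 and 4. ∎

Part 1 lowers the exponent of $\log n$ in the clean space of (1). Part 2 keeps the clean space of (1) and lowers its catalytic space. Both apply to all of $\mathsf{NC}^3$. Part 3 comes within a factor $\log\log n$ of $\mathsf{NC}^2\subseteq\mathsf{CL}$. For comparison with part 4, the inclusion $\mathsf{TC}^1\subseteq\mathsf{CL}$ gives fan-in-two depth $O(\log n\log\log n)$.

Theorem 1 follows from a statement about composition. Iterating a space-$L$ function $r$ times ordinarily costs space $O(rL)$. With a catalytic tape, each further iteration costs only $O(\log L)$ clean bits.

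**Theorem 3 (iteration).** Let $N,r\le 2^{O(L)}$. For $z\in\{0,1\}^n$ let $f_z:\{0,1\}^N\to\{0,1\}^N$. Suppose the $i$-th bit of $f_z(y)$ is computable from read-only $(z,y,i)$ in deterministic space $O(L)$. Then any given bit of the $r$-fold iterate $f_z^{\,r}(0^N)$ is computable with clean space $O(L+r\log L)$ and catalytic space $2^{O(L)}$.

The main ingredient is the following register program. Its terms are defined in Section 2.

**Theorem 4 (matrix products).** Let $K$ be a commutative ring with identity, and let $k\ge2$. The product $M_1\cdots M_k$ of $w\times w$ matrices over $K$ has a clean register program with $O((kw)^6)$ registers and at most $32\lceil\log_{3/2}k\rceil+8$ calls. The program has $O(\log k)$ phases and integer coefficients, and it can be written out in space $O(\log(kw))$.

Together with Lemma 5 below, this computes $M^d$ with $O(\log d)$ calls and $O((dw)^6)$ registers.

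### 1.3 The idea

Suppose a subroutine adds a value $v$ to a register that initially holds $\tau$. Before the subroutine we can read $a=-\tau$, and afterwards we can read $b=\tau+v$. These are additive shares of $v$, though we never see both at once. This is the viewpoint of private information retrieval, which Henzinger, Pyne and Ragavan [HPR26] connected to catalytic computation.

Let $a$ and $b$ be shares of all *short* partial products of the matrices. We prove an identity of the form
$$
\text{longer partial product}=H(a;M)+H(b;M),
$$
where $H$ has degree at most two in the entries of the original matrices $M=(M_1,\dots,M_k)$.

We can therefore add $H(a;M)$ to a new register, run the subroutine for short products *once*, and then add $H(b;M)$. Each of the two additions takes four calls. So increasing the length by a constant factor adds a constant to the number of calls, whereas ordinary composition multiplies that number by a constant.

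The identity involves products with gaps, represented as tensors. We show that two gaps are enough for the recursion to close.

## 2. Register programs

Fix a commutative ring $K$ with identity. A register program with input $\xi\in K^m$ acts on registers holding elements of $K$, with arbitrary initial contents. A *block* is a tuple of registers. The program is a sequence of *phases* of two kinds.

* A **call** performs $Z\leftarrow Z+\xi$ or $Z\leftarrow Z-\xi$ on a block $Z$ of $m$ registers.
* An **update** performs $Y\leftarrow Y+p(U)$, where $Y$ and $U$ are disjoint blocks and $p$ is a fixed vector of polynomials.

In the terminology of [AFMSV25], a call accesses each input variable once, and an update is a batch of basic instructions. To *write out* a program is to list its phases, giving each polynomial as a sum of monomials with repetitions allowed.

A program is inverted by reversing the order of its phases and negating each increment. It *cleanly computes* $f$ if, for all initial contents, it adds $f(\xi)$ to a designated output block and restores every other register.

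We use two standard constructions.

**Lemma 5 (affine changes).** Suppose $f$ has a clean program with $q$ calls. Let $A$ be an affine map and $B$ a linear map. Then $\eta\mapsto B(f(A(\eta)))$ has a clean program with $4q$ calls, all made to a single block $W$. It uses two new blocks, namely $W$ and a new output block. The number of phases grows by a constant factor.

*Proof.* Write $A(\eta)=A_0+A_1\eta$. Replace each call $Z\leftarrow Z\pm A(\eta)$ by
$$
Z\leftarrow Z\mp A_1W;\quad W\leftarrow W+\eta;\quad Z\leftarrow Z\pm(A_0+A_1W);\quad W\leftarrow W-\eta .
$$
The resulting program $P$ cleanly adds $f(A(\eta))$ to its output block $O$. With a new output block $O'$, run
$$O'\leftarrow O'-B(O);\quad P;\quad O'\leftarrow O'+B(O);\quad P^{-1}.\qquad∎$$

The next lemma is the multiplication trick of Ben-Or and Cleve [BC92], as adapted in [BCKLS14].

**Lemma 6 (quadratic step).** Let $Y,U$ be disjoint blocks, and let $Q(U;\xi)$ be a vector of polynomials of total degree at most two in $\xi$. Then
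$$Y\leftarrow Y+Q(U;\xi)$$
can be performed with four calls and $O(1)$ updates. It uses $2(m+1)$ auxiliary registers and restores every register outside $Y$.

*Proof.* Put $\hat\xi=(1,\xi)$. Padding each monomial with the constant coordinate, write $Q(U;\xi)=D(U;\hat\xi,\hat\xi)$, where $D$ is bilinear in its last two arguments. With auxiliary blocks $Z,Z'$, execute the following rows in order:
$$
\begin{array}{ll}
Y\leftarrow Y+D(U;Z,Z'); & Z\leftarrow Z+\hat\xi;\\
Y\leftarrow Y-D(U;Z,Z'); & Z'\leftarrow Z'+\hat\xi;\\
Y\leftarrow Y+D(U;Z,Z'); & Z\leftarrow Z-\hat\xi;\\
Y\leftarrow Y-D(U;Z,Z'); & Z'\leftarrow Z'-\hat\xi.
\end{array}
$$
Adding $\pm\hat\xi$ takes one call and one constant update. The blocks $Z,Z'$ return to their initial contents $\zeta,\zeta'$. Suppressing $U$, the total added to $Y$ is
$$
D(\zeta,\zeta')-D(\zeta+\hat\xi,\zeta')+D(\zeta+\hat\xi,\zeta'+\hat\xi)-D(\zeta,\zeta'+\hat\xi)=D(\hat\xi,\hat\xi).\qquad∎
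$$

## 3. An identity for shares of partial products

### 3.1 Products with gaps

Regard a position $i\in[k]=\{1,\dots,k\}$ as an edge of a path, with endpoints $i-1$ and $i$. For $R\subseteq[k]$, let $\partial R\subseteq\{0,\dots,k\}$ be the set of points that are an endpoint of exactly one edge of $R$.

A *run* of $R$ is a maximal interval of consecutive integers in $R$. If $R$ has $h$ runs, then $|\partial R|=2h$. The set $\partial R$ determines $R$.

Let $V(R)$ be the $K$-module of functions $[w]^{\partial R}\to K$. An element of $V(R)$ is thus a tensor with one index for each boundary point. In particular, $V(\emptyset)=K$.

If $R$ and $S$ are disjoint, then $\partial(R\cup S)$ is the symmetric difference of $\partial R$ and $\partial S$. For $f\in V(R)$ and $g\in V(S)$, define $fg\in V(R\cup S)$ by summing over the shared indices:
$$
(fg)(\sigma)=\sum_{\rho\in[w]^{\partial R\cap\partial S}} f\big((\sigma,\rho)|_{\partial R}\big)\;g\big((\sigma,\rho)|_{\partial S}\big).
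$$

This product is bilinear and commutative. It is also associative. Indeed, for three pairwise disjoint sets, no point lies in all three boundaries. So either bracketing multiplies the three entries and sums over the indices of exactly those points that lie in two boundaries. Every product below is between tensors on pairwise disjoint sets.

Define $x_i\in V(\{i\})$ by $x_i(\sigma)=M_i[\sigma(i-1),\sigma(i)]$, and put
$$
x(R)=\prod_{i\in R}x_i,\qquad x(\emptyset)=1.
$$
Then $x(R)x(S)=x(R\cup S)$ for disjoint $R,S$. Concretely, $x(R)$ is the tensor product of the matrix products along the runs of $R$. In particular, $x([k])=M_1\cdots M_k$.

Commutativity here says nothing about the matrices commuting. The positions determine which indices are contracted, so $x_1x_2$ and $x_2x_1$ both denote $M_1M_2$.

### 3.2 The identity

Let $\pi=(I_1,I_2,I_3)$ be a partition of $R$. A *segment* of a set is its intersection with an interval, and it may be empty. Let $\mathcal N(\pi)$ be the family consisting of

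* every segment of a part, and
* every union of one whole part with a segment of a different part.

An *assignment* $u$ chooses a tensor $u(S)\in V(S)$ for every $S\in\mathcal N(\pi)$. Whenever $i\notin S$ and both $S$ and $S\cup\{i\}$ are in $\mathcal N(\pi)$, define the *defect*
$$
\delta u(S,i)=u(S\cup\{i\})-u(S)\,x_i .
$$

For a set $T$, write $T_{<i}=\{t\in T:t<i\}$, and similarly for the other inequalities. Write $T_{i,j}=\{t\in T:i<t<j\}$. For an ordering $(S,S',T)$ of the three parts, define
$$
\begin{aligned}
\Phi_{S,S',T}(u)={}&u(S\cup T)\,u(S')\;-\;\sum_{i\in T}\delta u(S\cup T_{<i},i)\;u(S'\cup T_{>i})\\
&+2\sum_{\substack{i,j\in T\\ i<j}}\delta u(S\cup T_{<i},i)\;\delta u(S'\cup T_{i,j},j)\;u(T_{>j}).
\end{aligned}
$$
Finally, let
$$
H_\pi(u)=\Phi_{I_1,I_2,I_3}(u)+\Phi_{I_2,I_3,I_1}(u)+\Phi_{I_3,I_1,I_2}(u)-2\,u(I_1)u(I_2)u(I_3).
$$

Every term lies in $V(R)$ and evaluates $u$ only on $\mathcal N(\pi)$. The matrices enter only through the defects, and each term has at most two defects. Hence **each entry of $H_\pi(u)$ has degree at most two in the entries of $M_1,\dots,M_k$**, when the entries of $u$ are regarded as independent variables.

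**Lemma 7 (key identity).** If $a(S)+b(S)=x(S)$ for every $S\in\mathcal N(\pi)$, then
$$
H_\pi(a)+H_\pi(b)=x(R).
$$

*Proof.* **Step 1: the defects are opposite.** Since $x(S\cup\{i\})=x(S)x_i$, we have
$$
\delta a(S,i)=-\delta b(S,i).\tag{2}
$$

**Step 2: telescoping.** Fix an ordering $(S,S',T)$ of the parts and any assignment $u$. For $i\in T$,
$$
\delta u(S\cup T_{<i},i)\,x(T_{>i})=u(S\cup T_{\le i})\,x(T_{>i})-u(S\cup T_{<i})\,x(T_{\ge i}).
$$
The sum over $i\in T$ telescopes to $u(S\cup T)-u(S)x(T)$. Thus
$$
u(S)\,x(T)=u(S\cup T)-\sum_{i\in T}\delta u(S\cup T_{<i},i)\,x(T_{>i}).\tag{3}
$$
The same argument, with $S'$ and $T_{>i}$ in place of $S$ and $T$, gives
$$
u(S')\,x(T_{>i})=u(S'\cup T_{>i})-\sum_{j\in T_{>i}}\delta u(S'\cup T_{i,j},j)\,x(T_{>j}).\tag{4}
$$

For $i<j$ in $T$, put
$$C_{ij}(u)=\delta u(S\cup T_{<i},i)\;\delta u(S'\cup T_{i,j},j).$$
Multiplying (3) by $u(S')$ and substituting (4) gives
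$$
\begin{aligned}
u(S)u(S')x(T)={}&u(S\cup T)u(S')-\sum_{i\in T}\delta u(S\cup T_{<i},i)\,u(S'\cup T_{>i})\\
&+\sum_{i<j}C_{ij}(u)\,x(T_{>j}).
\end{aligned}
$$
Comparing this with the definition of $\Phi$, we obtain
$$
\Phi_{S,S',T}(u)=u(S)u(S')x(T)+\sum_{i<j}C_{ij}(u)\big(2u(T_{>j})-x(T_{>j})\big).\tag{5}
$$

**Step 3: cancellation.** By (2), $C_{ij}(a)=C_{ij}(b)$. By hypothesis,
$$\big(2a(T_{>j})-x(T_{>j})\big)+\big(2b(T_{>j})-x(T_{>j})\big)=0.$$
So when we add (5) for $u=a$ and for $u=b$, the sums cancel:
$$
\Phi_{S,S',T}(a)+\Phi_{S,S',T}(b)=\big(a(S)a(S')+b(S)b(S')\big)\,x(T).\tag{6}
$$

**Step 4: majority.** Write $a_p=a(I_p)$ and $b_p=b(I_p)$, so that $x(I_p)=a_p+b_p$. By (6),
$$
\begin{aligned}
H_\pi(a)+H_\pi(b)={}&(a_1a_2+b_1b_2)(a_3+b_3)+(a_2a_3+b_2b_3)(a_1+b_1)\\
&+(a_3a_1+b_3b_1)(a_2+b_2)-2a_1a_2a_3-2b_1b_2b_3.
\end{aligned}
$$
Each of the six mixed monomials occurs once. Each of $a_1a_2a_3$ and $b_1b_2b_3$ has coefficient $3-2=1$. The right side is therefore $(a_1+b_1)(a_2+b_2)(a_3+b_3)=x(R)$. ∎

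## 4. Proof of Theorem 4

### 4.1 A family of sets closed under the identity

Let $m_0=2$ and $m_{t+1}=\lfloor 3m_t/2\rfloor$. Then $m_{t+1}-1\ge\frac32(m_t-1)$, so $m_t>(3/2)^t$. Let $t^*$ be the least $t$ with $m_t\ge k$, and put $J=2t^*\le2\lceil\log_{3/2}k\rceil$.

Define families of subsets of $[k]$ by
$$
\begin{aligned}
\mathcal R_{2t}&=\{R:\ R\text{ has at most 3 runs and }|R|\le m_t\},\\
\mathcal R_{2t+1}&=\mathcal R_{2t}\cup\{R:\ R\text{ has at most 2 runs and }|R|\le m_{t+1}\}.
\end{aligned}
$$
Then $\mathcal R_0\subseteq\mathcal R_1\subseteq\dots\subseteq\mathcal R_J$. The family $\mathcal R_0$ consists of all sets of size at most two, including $\emptyset$. Also $[k]\in\mathcal R_J$.

**Lemma 8.** For $1\le\ell\le J$, every $R\in\mathcal R_\ell\setminus\mathcal R_{\ell-1}$ has a partition $\pi(R)$ into three parts with $\mathcal N(\pi(R))\subseteq\mathcal R_{\ell-1}$.

*Proof.* Passing to a segment increases neither the size nor the number of runs, and both quantities are subadditive under unions. It therefore suffices to bound the total size and the total number of runs of any two parts.

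*Case $\ell=2t+1$.* Here $R$ has at most two runs, and $|R|\le 3m_t/2$. List $R$ in increasing order and cut the list into three consecutive parts whose sizes differ by at most one, larger parts first. Any two parts have total size at most
$$|R|-\lfloor|R|/3\rfloor=\lceil2|R|/3\rceil\le m_t.$$
Since $R$ has at most one gap, at most one part has two runs, and the others have one. So any two parts have at most three runs in total. Hence $\mathcal N(\pi(R))\subseteq\mathcal R_{2t}$.

*Case $\ell=2t+2$.* Here $|R|\le m_{t+1}$. Since $R\notin\mathcal R_{2t+1}$, it has exactly three runs. Take these as the parts. Any two parts have two runs and at most $m_{t+1}$ elements in total. Hence $\mathcal N(\pi(R))\subseteq\mathcal R_{2t+1}$. ∎

### 4.2 The program

The input is the vector of the $kw^2$ entries of $M_1,\dots,M_k$. For each $R\in\mathcal R_J$, allocate a block $Y_R$ holding an element of $V(R)$. We construct programs $P_0,\dots,P_J$ with the following property.

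> For all initial contents, $P_\ell$ adds $x(R)$ to $Y_R$ for every $R\in\mathcal R_\ell$, and it restores every other register.

For $R\in\mathcal R_0$, the entries of $x(R)$ have degree at most two in the input. So $P_0$ is a single quadratic step (Lemma 6).

For $\ell\ge1$, let $Y$ denote the current contents of the blocks $(Y_S)_{S\in\mathcal R_{\ell-1}}$. The program $P_\ell$ is:

1. For all $R\in\mathcal R_\ell\setminus\mathcal R_{\ell-1}$ at once, do $Y_R\leftarrow Y_R+H_{\pi(R)}(-Y)$.
2. Run $P_{\ell-1}$.
3. For all $R\in\mathcal R_\ell\setminus\mathcal R_{\ell-1}$ at once, do $Y_R\leftarrow Y_R+H_{\pi(R)}(Y)$.

By Lemma 8, the increments in lines 1 and 3 are well defined. They depend only on the input and on blocks disjoint from those being changed, and they have degree at most two in the input. So each of these two lines is a single quadratic step.

**Correctness.** Let $\tau_S$ be the initial content of $Y_S$. For $S\in\mathcal R_{\ell-1}$, put
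$$a(S)=-\tau_S,\qquad b(S)=\tau_S+x(S).$$
Fix $R\in\mathcal R_\ell\setminus\mathcal R_{\ell-1}$. Line 1 adds $H_{\pi(R)}(a)$ to $Y_R$. By induction, line 2 changes $Y_S$ to $b(S)$ for every $S\in\mathcal R_{\ell-1}$ and has no other effect. Line 3 then adds $H_{\pi(R)}(b)$ to $Y_R$.

By Lemma 7, the total added to $Y_R$ is $x(R)$. The blocks indexed by $\mathcal R_{\ell-1}$ received their required increments in line 2. This proves the property.

To compute the product cleanly into an output block $O$, run
$$
O\leftarrow O-Y_{[k]};\qquad P_J;\qquad O\leftarrow O+Y_{[k]};\qquad P_J^{-1}.
$$

### 4.3 Resources

**Calls and phases.** The program $P_\ell$ runs $P_{\ell-1}$ exactly once. So $P_J$ unrolls into $2J+1$ quadratic steps: line 1 for $\ell=J,\dots,1$, then $P_0$, then line 3 for $\ell=1,\dots,J$. The clean program has $O(\log k)$ phases, and its number of calls is
$$8(2J+1)\le32\lceil\log_{3/2}k\rceil+8.$$

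**Registers.** Each $R\in\mathcal R_J$ is determined by its at most six boundary points. Thus there are $O(k^6)$ blocks $Y_R$, each with at most $w^6$ registers. The output block and the auxiliary blocks of Lemma 6, which all steps share, add $O(kw^2)$ registers.

**Uniformity.** A register is named by $O(1)$ integers of size at most $\max(k,w)$. For a register of $Y_R$, these are the boundary points of $R$ and their indices. From the boundary of $R$, space $O(\log k)$ suffices to compute the least $\ell$ with $R\in\mathcal R_\ell$, the partition $\pi(R)$, and each set appearing in $H_{\pi(R)}$.

Expanding the defects writes $H_{\pi(R)}(\pm Y)$ as a sum of $O(k^2)$ terms. Each term is $\pm1$ or $\pm2$ times a product of at most three tensors $Y_S$ and at most two tensors $x_i$. Each factor has at most six indices. So an entry of the product is a sum of monomials over $O(1)$ indices in $[w]$. The entries of $x(R)$ used in $P_0$ have the same form.

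All these monomials can be listed with $O(1)$ counters of $O(\log(kw))$ bits. The polynomial $D$ of Lemma 6 is obtained from them one monomial at a time. Hence the whole program can be written out in space $O(\log(kw))$. This proves Theorem 4. ∎

## 5. Proof of Theorem 3

We work over $K=\mathbb F_2$. Each register is then one bit of the catalytic tape, and every initial tape content is valid. Fix the input $z$.

### 5.1 One application of $f_z$ is a matrix product

Let $\Gamma$ be the set of configurations of the machine computing $f_z(y)_i$. A configuration records the index $i$, the state, the work tape and the head positions. It does not record $y$ or $z$. Thus $w:=|\Gamma|=2^{O(L)}$.

Each $\gamma\in\Gamma$ reads at most one bit $y_{p(\gamma)}$ of $y$. Let $\gamma^0$ and $\gamma^1$ be its successors when that bit is $0$ and $1$. If no bit is read, take $p(\gamma)=1$ and $\gamma^0=\gamma^1$. A halting configuration is its own successor, and a transition that would leave $\Gamma$ is replaced by a self-loop. Define
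$$
M(y)[\gamma,\gamma']=(1+y_{p(\gamma)})\,\mathbf 1[\gamma'=\gamma^0]+y_{p(\gamma)}\,\mathbf 1[\gamma'=\gamma^1].
$$

This matrix is affine in $y$. Each row has exactly one $1$, in the column of the next configuration. From its starting configuration $\gamma_i$ for index $i$, the machine halts within $w$ steps. Therefore
$$
f_z(y)_i=\sum_{\gamma\text{ accepting}}M(y)^{w}[\gamma_i,\gamma].
$$

So $f_z$ is an affine map, followed by a product of $w$ matrices, followed by a linear map. The coefficients of the affine and linear maps are computable from $z$ in space $O(L)$.

Theorem 4 and Lemma 5 now give a clean program $\Pi$ for $f_z$ with these properties:

* it has $2^{O(L)}$ registers and $O(L)$ phases;
* all its calls are made to one block $W$, disjoint from its output block;
* given $z$, it can be written out in space $O(L)$.

Any one update of $\Pi$ can be executed in clean space $O(L)$, given its phase number. For each target bit, we enumerate the monomials of its increment, evaluate them by reading the catalytic tape, and add their sum to the target. The targets can be processed one at a time because they are disjoint from the registers being read.

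### 5.2 The recursion

Put $y^{(t)}=f_z^{\,t}(0^N)$. On the catalytic tape, allocate blocks $O_0,\dots,O_r$ of $N$ bits each. For $1\le t\le r$, let $\Pi_t$ be a copy of $\Pi$ whose block $W$ is $O_{t-1}$, whose output block is $O_t$, and whose other registers are private. This takes $r\cdot2^{O(L)}=2^{O(L)}$ catalytic bits.

The procedure $\mathrm{Run}(0)$ does nothing. For $t\ge1$, the procedure $\mathrm{Run}(t)$ executes $\Pi_t$, replacing every call by $\mathrm{Run}(t-1)$.

We claim that $\mathrm{Run}(t)$ adds $y^{(t)}$ to $O_t$ and restores the rest of the tape. For $t=0$ this holds because $y^{(0)}=0$. Suppose it holds for $t-1$. Since signs are irrelevant over $\mathbb F_2$, $\mathrm{Run}(t-1)$ has exactly the effect of a call of $\Pi_t$ on input $y^{(t-1)}$. The claim for $t$ follows because $\Pi$ cleanly computes $f_z$.

To find the $i$-th bit of $y^{(r)}$, store the $i$-th bit of $O_r$, execute $\mathrm{Run}(r)$, and add the stored bit to the new $i$-th bit of $O_r$. Keep this sum in clean space, and execute $\mathrm{Run}(r)$ again to restore the tape.

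### 5.3 Clean space

A recursive invocation is a phase of its own, so it never occurs in the middle of an update. A suspended invocation of $\mathrm{Run}$ therefore needs to remember only its phase number, which takes $O(\log L)$ bits. Its level $t$ is determined by its position on the stack. The whole stack takes $O(r\log L)$ bits.

The active invocation uses $O(L)$ further bits to identify its current phase and, if that phase is an update, to execute it. This space is released after each phase and is shared by all levels. The total clean space is $O(L+r\log L)$. ∎

## 6. Proof of Theorem 1

Let the circuit for inputs of length $n$ have $N=n^{O(1)}$ gates. We may assume $\Delta\le N$. For an input $z$, define $g_z:\{0,1\}^N\to\{0,1\}^N$ as follows.

* If $v$ is an input or constant gate, $g_z(y)_v$ is its value on $z$.
* Otherwise, $g_z(y)_v$ is the operation of $v$ applied to the bits of $y$ at the predecessors of $v$.

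By induction on $d$, a gate of depth $d$ holds its true value in $g_z^{\,j}(0^N)$ for every $j\ge d+1$.

Let $f_z=g_z^{\,L}$. A bit of $f_z(y)$ is the value of a fan-in-two formula of depth at most $L$ in the bits of $y$ and $z$. We evaluate this formula depth-first, as in Borodin [Bor77]. We store the root gate, the current path as at most $L$ left/right choices, and $O(1)$ bits of partial results per level. Whenever the current gate is needed, we recompute it by following the path from the root, which takes space $O(\log n)$ by uniformity. So each bit of $f_z(y)$ is computable in space $O(L)$.

With $r=\lceil(\Delta+1)/L\rceil$, the output of the circuit is a bit of $f_z^{\,r}(0^N)$. Theorem 3 computes it with catalytic space $2^{O(L)}$ and clean space
$$
O(L+r\log L)=O\Big(L+\frac{\Delta\log L}{L}\Big).\qquad∎
$$

## 7. What remains open

We do not prove $\mathsf{NC}^2\subseteq\mathsf{CL}$. The remaining factor $\log\log n$ in Corollary 2(3) is the logarithm of the number of phases in Theorem 4. An equally uniform program over $\mathbb F_2$ with polynomially many registers and $O(1)$ phases would remove it.

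Our bounds for $\mathsf{SAC}^2$, like (1), use superpolynomial catalytic space. We do not know whether $\mathsf{SAC}^2$ can be decided with $o(\log^2n)$ clean space and polynomial catalytic space.
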